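\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathsf D}
\newcommand{\eps}{\varepsilon}

\title[Scattering or finite time blow-up for supercritical wave equations]{Radial solutions of focusing supercritical wave equations scatter or blow up in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing wave equation with an odd energy supercritical power in dimensions $d\ge4$. Without assuming any a priori bound, we prove that every global radial solution in the critical Sobolev space scatters, and that near a finite blow-up time $T$ the critical norm is at least $c|\log(T-t)|^{1/2}$. This rate is attained for the cubic equation. The proof rests on a universal pointwise bound in light cones.
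\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about real-valued solutions of the focusing wave equation
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad (t,x)\in I\times\R^d,\qquad \vec u(0)=(u_0,u_1),
\end{equation}
where $\vec u=(u,\partial_tu)$. Set
\[
\alpha=\frac2{p-1},\qquad s_p=\frac d2-\alpha,\qquad \HH=\dot H^{s_p}\times\dot H^{s_p-1}(\R^d).
\]
The map $u\mapsto\lambda^\alpha u(\lambda t,\lambda x)$ preserves both the equation and the norm of $\HH$. The equation is energy supercritical when $s_p>1$, that is, $p>\frac{d+2}{d-2}$. Our main result is the following.

\begin{Theorem}\label{main}
Let $d\ge4$ and let $p>\frac{d+2}{d-2}$ be an odd integer. Let $u$ be the solution of \eqref{nlw} with radial data $(u_0,u_1)\in\HH$, and let $T_+$ be its maximal forward time of existence.
\begin{enumerate}
\item[(a)] If $T_+=\infty$, then $u$ scatters: there is a free wave $u_L$ such that $\|\vec u(t)-\vec u_L(t)\|_\HH\to0$ as $t\to\infty$.
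\item[(b)] If $T_+<\infty$, then, with a constant $c>0$ depending only on $d$ and $p$,
\[
\liminf_{t\to T_+}\frac{\|\vec u(t)\|_\HH^2}{|\log(T_+-t)|}\ge c .
\]
\end{enumerate}
\end{Theorem}

In particular, a radial solution that is bounded in $\HH$ along one sequence of times tending to $T_+$ is global and scatters. Under a bound for all times, this conclusion is due to Duyckaerts, Kenig and Merle \cite{DKM14} for $d=3$, to Dodson and Lawrie \cite{DL15} for $d=5$, and to Camliyurt and Kenig for odd $d\ge7$ \cite{CK23} and for $d=4$ \cite{CK25}. The last paper is our starting point. See \cite{KM11,KV11} for the defocusing equation. In dimension three, Duyckaerts and Roy \cite{DR17} and Duyckaerts and Yang \cite{DY18} showed that the critical norm of a nonscattering radial solution tends to infinity.

These theorems give no rate, and they allow global solutions whose critical norm is unbounded. Both problems are raised, for $d=3$, in the introduction of \cite{DY18}: whether global solutions can blow up at infinite time, and whether the critical norm has an explicit lower bound like that of Merle and Rapha\"el \cite{MR08} for the Schr\"odinger equation. Theorem~\ref{main} settles both for radial solutions and odd powers in every dimension $d\ge4$. Since the set of scattering data is open, it also shows that every radial solution on the boundary of that set blows up in finite time.

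The a priori bound of the earlier works is replaced by an estimate that holds for all radial solutions.

\begin{Theorem}\label{univ}
Let $d\ge4$ and let $p\ge\frac{d+1}{d-3}$ be real. There is $M_0=M_0(d,p)\ge1$ such that every radial $C^2$ solution of \eqref{nlw} on a double cone $\{|t-t_0|+|x|\le R\}$ satisfies
\[
|u(t_0,x)|\le M_0R^{-\alpha}\qquad\text{for }|x|=R .
\]
\end{Theorem}

For $d\ge4$ every odd supercritical power satisfies $p\ge\frac{d+1}{d-3}$, with equality exactly when $(d,p)$ is $(4,5)$ or $(5,3)$. The same exponent appears in the study of self-similar profiles \cite{DD21}. Theorem~\ref{univ} is a hyperbolic counterpart of an estimate of Matano and Merle \cite{MM04} for the supercritical heat equation. For waves, scale-invariant bounds in light cones go back to Merle and Zaag \cite{MZ03}, for powers up to the conformal one; the bounds of \cite{HZ13,KSV14} for larger powers are not scale invariant. Our method does not cover $d=3$ or nonradial solutions.

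\begin{Remark}
For $p=3$ and $d\ge5$, Glogi\'c and Sch\"orkhuber \cite{GS21} found the solution
\[
u^*(t,x)=\frac{2\sqrt{2(d-1)(d-4)}\,(T-t)}{(d-4)(T-t)^2+3|x|^2}.
\]
Take $T$ small and cut off its data smoothly outside $\{|x|\le2\}$. By finite speed of propagation, the resulting solution equals $u^*$ for $|x|\le3/2$ and is smooth up to time $T$ for $|x|\ge1$. It is a sum of $O(|\log(T-t)|)$ almost orthogonal dyadic pieces, each of size $O(1)$ in $\HH$. So the rate in (b) is optimal for the cubic equation. The time reversal of $u^*$ is global and does not scatter, and its data miss $\HH$ only by a logarithm. Thus (a) fails just outside $\HH$; see also \cite{KS17}.
\end{Remark}

\subsection{Outline of the proof of Theorem~\ref{main}}

Section~\ref{s2} collects the local theory, three energy identities, and a criterion for scattering in terms of the size of $|x|^\alpha u$.

In Section~\ref{s3} we prove Theorem~\ref{univ}. We use $r=|x|$ as the evolution variable, a classical device for one-dimensional waves. In that direction the focusing equation becomes defocusing, and the energy vanishes on the axis. The energy can grow only through the inverse square potential, and the nonlinearity absorbs this term up to a universal error. The error is integrable at $r=0$ when $p>\frac{d+1}{d-3}$. At the endpoint it diverges logarithmically, and we add an iteration over scales.

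In Section~\ref{s4} we rescale the solution at late times, or near a blow-up point, and pass to the limit. The limits have no incoming radiation. We then state a rigidity result: a limit for which $|x|^\alpha u$ is small outside a cylinder is zero.

In Section~\ref{s5} we deduce that a concentration of $|x|^\alpha u$ is always preceded by another one at a larger, comparable scale. Tracing concentration backward in this way is in the spirit of \cite{MR08,T21}. For a global solution the resulting chain cannot exist. For a blow-up solution it leaves a fixed amount of critical norm at every scale.

Sections~\ref{s6}--\ref{s7} prove the rigidity result. Part~I obtains decay by commuting with $r^2(\partial_t+\partial_r)$, as in the classical Laplace cascade and in \cite{AAG18}. Part~II shows that nonradiative solutions are stationary. This is the theme of the channels of energy method of \cite{DKM14}, but our argument does not depend on the parity of $d$.

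\section{A review of the local theory}\label{s2}

Except in the proof of Theorem~\ref{univ}, $d$ and $p$ are as in Theorem~\ref{main}. All solutions are radial. Constants depend only on $d$ and $p$ unless we say otherwise. We put
\[
m=\frac{d-1}2,\qquad \mu=m(m-1),\qquad\sigma=m(p-1),\qquad\gamma=m-\alpha=s_p-\frac12 .
\]
The condition $p\ge\frac{d+1}{d-3}$ means $\gamma\ge1$. Note that $\mu\ge3/4$ and $\sigma>2$.

\subsection{The Cauchy problem}
We use the standard theory; see \cite{LS95} and \cite[Section~2]{CK23}. Let $q=(d+1)(p-1)/2$. Data in $\HH$ give a unique maximal solution with $\vec u\in C([0,T];\HH)$ and $u\in L^q([0,T]\times\R^d)$ for every $T<T_+$. It depends continuously on the data in these norms, and it is smooth if the data are in $C_c^\infty$. If $T_+<\infty$, then $\vec u(t)$ has no limit in $\HH$ as $t\to T_+$.

Let $w=r^mu$ and $\phi=r^\alpha u=r^{-\gamma}w$, and define the scale-invariant quantity
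\[
e(t,b)=b^{1-2\gamma}\int_0^b\big(w_t^2+w_r^2+r^{-2}w^2\big)(t,r)\,dr .
\]
By Fubini's theorem and Hardy's inequality, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{hardy}
\int_0^\infty e(t,b)\frac{db}b\le C\|\vec u(t)\|_\HH^2,\qquad \phi(t,b)^2\le e(t,b)\le C\int_b^{2b}e(t,b')\frac{db'}{b'} .
\end{equation}
Hence $e(t,b)\le C\|\vec u(t)\|_\HH^2$ and $e(t,b)\to0$ as $b\to\infty$. Moreover $\phi$ is continuous for $t<T_+$ and vanishes on the axis $r=0$.

\subsection{Identities in null coordinates}
Let $\xi=t-r$ and $\eta=t+r$. We write $w(t,r)=w[\xi,\eta]$, with square brackets for null coordinates. The equation becomes
\begin{equation}\label{1d}
4w_{\xi\eta}=w_{tt}-w_{rr}=Q,\qquad Q=r^{\gamma-2}g(\phi),\qquad g(\phi)=|\phi|^{p-1}\phi-\mu\phi .
\end{equation}
Define
\[
G=r^{2\gamma-2}\Big(\frac{|\phi|^{p+1}}{p+1}-\frac\mu2\phi^2\Big),\qquad B=r^{2\gamma-3}\Big(\mu\phi^2-\frac{\sigma}{p+1}|\phi|^{p+1}\Big).
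\]
If $G$ is viewed as a function of $(r,w)$, its partial derivatives are $B$ and $Q$. Therefore
\begin{equation}\label{null}
\partial_\eta(2w_\xi^2)-\partial_\xi G=\tfrac12B,\qquad \partial_\xi(2w_\eta^2)-\partial_\eta G=-\tfrac12B .
\end{equation}
The focusing sign gives
\begin{equation}\label{signs}
G\ge r^{2\gamma-2}\big(c|\phi|^{p+1}-C\big),\qquad B\le r^{2\gamma-3}\big(C-c|\phi|^{p+1}\big).
\end{equation}

Let $\TT(a,b)=\{a\le\xi\le\eta\le b\}$. This triangle has its base on the axis and its apex at $[a,b]$. For a $C^2$ solution, $w$, $\nabla w$ and $G$ vanish on the axis. Integrating the sum and the difference of \eqref{null} over $\TT(a,b)$ gives
\begin{gather}
\FF(a,b):=\int_a^b(2w_\eta^2-G)[a,\eta]\,d\eta=\int_a^b(2w_\xi^2-G)[\xi,b]\,d\xi,\label{energy}\\
\int_a^b(2w_\eta^2+G)[a,\eta]\,d\eta+\int_a^b(2w_\xi^2+G)[\xi,b]\,d\xi=\iint_{\TT(a,b)}B\,d\xi\,d\eta .\label{side}
\end{gather}
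Now combine \eqref{null} with the weights $b-\xi$ and $b-\eta$. This is the dilation identity, used for blow-up in \cite{HZ13,KSV14}:
\[
\int_a^b2(b-\xi)w_\xi^2[\xi,b]\,d\xi-\iint_{\TT(a,b)}(2G+rB)\,d\xi\,d\eta=\int_a^b\big(2(b-\eta)w_\eta^2-(b-a)G\big)[a,\eta]\,d\eta .
\]
It implies
\begin{equation}\label{dil}
\frac{\sigma-2}{p+1}\iint_{\TT(a,b)}r^{2\gamma-2}|\phi|^{p+1}\,d\xi\,d\eta\le(b-a)\FF(a,b).
\end{equation}
Finally, for $a<a'<b$,
\[
w[a,b]=w[a,a']+w[a',b]-\frac14\int_a^{a'}\!\!\int_{a'}^bQ\,d\eta\,d\xi .
\]
So if $|\phi|\le M$ with $M\ge1$, and $0<h<y=b-a$, then
\begin{equation}\label{mod}
|w[a,b]-w[a+h,b]|+|w[a,b]-w[a,b-h]|\le CM^py^{\gamma-1}h\log(2y/h).
\end{equation}
The bound for the first difference uses $|\phi|\le M$ only where $a\le\xi\le a+h$.

A solution with data in $\HH$ is a limit of smooth solutions $u_n$ on compact time intervals. By \eqref{hardy}, $\phi_n\to\phi$ uniformly. The condition $\gamma\ge1$ is equivalent to $q\ge2p$, so $u_n^p\to u^p$ in $L^2_{\rm loc}$. By the linear energy inequality, the tangential derivatives of $w_n$ then converge in $L^2$ on null segments. Thus \eqref{energy}, \eqref{dil}, \eqref{mod} and the estimates of Section~\ref{s3} extend to solutions with data in $\HH$.

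\subsection{A scattering criterion}

\begin{Proposition}\label{crit}
There is $\eps_*>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $T_+=\infty$ and $|\phi|\le\eps_*$ for all large $t$, then $u$ scatters.
\item[(b)] If $T_+<\infty$, there are no $t_1<T_+$ and $\delta>0$ such that, for $t_1\le t<T_+$, the function $\phi$ is uniformly bounded and $|\phi|\le\eps_*$ where $r\le\delta$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For $d\ge3$, the operators $r^{-1}(-\Delta-z)^{-1}r^{-1}$ are bounded on $L^2$ uniformly in $z\notin[0,\infty)$ \cite{KY89}. By Kato's smoothing theory (see \cite{DA15}), solutions of $\partial_t^2v-\Delta v=f$ on $I=[t_1,t_2]$ therefore satisfy
\begin{equation}\label{kato}
\|v\|_{X}:=\|r^{-1}v\|_{L^2(I\times\R^d)}+\sup_I\|\vec v\|_{\dot H^{1/2}\times\dot H^{-1/2}}\le C\|\vec v(t_1)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+C\|rf\|_{L^2(I\times\R^d)} .
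\end{equation}
In both cases we may assume $|u|\le\eps_*r^{-\alpha}+C_1r^{-3\alpha/4}$ on $[t_1,T_+)$. In case (a), $C_1=0$. In case (b), we increase $t_1$ so that $C_1^{p-1}(T_+-t_1)^{1/2}\le\eps_*^{p-1}$.

Let $u_N=P_Nu$ be the Littlewood--Paley pieces of $u$, and let $a_N=N^\gamma\|u_N\|_X$ with $t_2<T_+$. Write
\[
u^p=\sum_{N}\big(u_{\le N}^p-u_{\le N/2}^p\big)=\sum_Nu_NV_N .
\]
The $N$th term has frequencies at most $2pN$. The maximal function of $r^{-\beta}$ is $O(r^{-\beta})$ for $0\le\beta<d$, so $|V_N|\le C(\eps_*^{p-1}r^{-2}+C_1^{p-1}r^{-3/2})$. Also $P_N$ is uniformly bounded on $L^2(r^2dx)$, since $r^2$ is an $A_2$ weight. Using $\|r^{-1/2}v\|_{L^2}\le C\|v\|_{\dot H^{1/2}}$ for the term containing $C_1$, we obtain
\begin{equation}\label{para}
N^\gamma\|rP_N(u^p)\|_{L^2(I\times\R^d)}\le C\eps_*^{p-1}\sum_{N'\ge N/(4p)}(N/N')^\gamma a_{N'} .
\end{equation}
By \eqref{kato}, $a\le C\mathbf c+\mathcal Aa$, where $\mathbf c_N=\|P_N\vec u(t_1)\|_\HH$ and $\mathcal A$ is a constant multiple of the positive operator on the right of \eqref{para}.

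Hardy's inequality gives the rough bound $a_N\le C(u,I)(1+N^{1/2})$. Since $\gamma>1/2$, for small $\eps_*$ the operator $\mathcal A$ has norm at most $1/2$ both on $\ell^2$ and on sequences of size $O(1+N^{1/2})$. Iterating, we get $\|a\|_{\ell^2}\le C\|\mathbf c\|_{\ell^2}$, uniformly in $t_2$. Hence
\[
\sum_NN^{2\gamma}\|rP_N(u^p)\|^2_{L^2([t_1,T_+)\times\R^d)}<\infty .
\]
Let $S(t)$ be the free propagator. By \eqref{kato} with zero data, $S(-t)\vec u(t)$ converges in $\HH$ as $t\to T_+$. This is scattering in case (a), and a contradiction in case (b).
\end{proof}

\section{Universal bounds in light cones}\label{s3}

\subsection{Proof of Theorem~\ref{univ}}
By scaling and time translation we work on $\TT=\TT(-1,1)=\{|t|+r\le1\}$, and we must bound $\phi(0,1)$. On an interval of length comparable to $1$ we have
\begin{equation}\label{gn}
\sup|f|^{(p+3)/2}\le C\int\big(f'^2+|f|^{p+1}+1\big),
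\end{equation}
as one sees by differentiating $|f|^{(p+3)/2}$.

\medskip\noindent\emph{The case $\gamma>1$.} Here $r^{2\gamma-3}$ is integrable on $\TT$. By \eqref{side} and \eqref{signs},
\[
\int_{-1}^1\big(w_\eta^2+r^{2\gamma-2}|\phi|^{p+1}\big)[-1,\eta]\,d\eta\le C .
\]
Apply \eqref{gn} to $w$ on the part of this side where $r\ge1/2$. The theorem follows.

\medskip\noindent\emph{The case $\gamma=1$.} Now $w=r\phi$. Let $K\ge2$ be the least number such that $|\phi|^{(p+3)/2}\le K$ on $\TT$, and $\int|\phi|^{p+1}dr/r\le K$ on every null segment in $\TT$ along which $r$ runs through an interval $[\rho/2,\rho]$. Let $\theta=\max(\frac p{p+1},\frac4{p+3})<1$. We will prove
\begin{equation}\label{goal}
Y:=|\phi(0,1)|^{(p+3)/2}+\sum_\pm\int_{1/2}^1|\phi(\pm(1-r),r)|^{p+1}dr\le CK^\theta\log^2K .
\end{equation}
Every point of $\TT$ is the apex of a subtriangle, and every segment as above is the outer half of a side of a subtriangle. So \eqref{goal}, rescaled to all subtriangles, gives $K\le2+CK^\theta\log^2K$, and hence $K\le C$.

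Put $M=K^{2/(p+3)}$ and $\Lambda=K^{10}$. Then $M^2\le K^\theta$ and $M^{p+1}\le K^2$. Define
\[
P(\rho)=\int_{|t|\le1-\rho}|\phi(t,\rho)|^{p+1}dt,\qquad D(\rho)=\int_\rho^1P(r)\frac{dr}r .
\]
For $0<\rho\le1/4$ let $h=\rho/\Lambda$, and define
\[
v(t,r)=\frac1{2h}\int_{-h}^hw(t+\tau,r)\,d\tau\qquad\text{on }\ \Omega=\{r\ge\rho,\ |t|+r\le1-h\}.
\]

\emph{Step 1. The gradient of $v$.} Using \eqref{1d}, transport $w_\eta[\xi+\tau,\eta+\tau]$ along its incoming ray to the outgoing line $\xi'=\eta-3h$. On that line the average in $\tau$ equals
\[
\frac{w[\eta-3h,\eta+h]-w[\eta-3h,\eta-h]}{2h}=O(M).
\]
Treat $v_\xi$ symmetrically. We obtain $|\nabla v|\le C(M+\Sigma)$, where
\[
\Sigma(t,r)=\sum_\pm\frac1{2h}\int_{-h}^h\int_h^r|g(\phi)|\big(t+\tau\pm(r-r'),r'\big)\frac{dr'}{r'}\,d\tau .
\]
By H\"older's inequality on dyadic segments, $\Sigma\le CK^\theta\log(r/h)$. By Fubini's theorem, $\int\Sigma(t,\rho)\,dt\le C(\log K+D(h)-D(\rho))$. Therefore
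\begin{equation}\label{grad}
|\nabla v|\le CK\log\frac rh,\qquad \int|\nabla v(t,\rho)|^2dt\le CK^\theta\log K\,\big(\log K+D(h)-D(\rho)\big).
\end{equation}

\emph{Step 2. The energy of $v$.} Let $\psi=v/r$. By \eqref{mod}, $|\phi(t+\tau,r)-\psi(t,r)|\le CM^p(h/r)^{3/4}$ for $|\tau|\le h$. Hence $v_{tt}-v_{rr}=r^{-1}g(\psi)+E$, and
\begin{equation}\label{err}
r|E||\nabla v|+\big||\psi(t,r)|^{p+1}-|\phi(t+\tau,r)|^{p+1}\big|\le CK^5(h/r)^{1/2}.
\end{equation}
By the choice of $\Lambda$, the right side is bounded on $[\rho,1]$, and so is its integral against $dr/r$. With $G$ and $B$ evaluated at $\psi$, we have
\[
\partial_r\big(\tfrac12|\nabla v|^2+G\big)-\partial_t(v_tv_r)=B-Ev_r .
\]
Integration over $\Omega$ gives
\[
\sum_\pm\int_\rho^{1-h}\big(\tfrac12(v_r\mp v_t)^2+G\big)\big(\pm(1-h-r),r\big)\,dr
=\int\big(\tfrac12|\nabla v|^2+G\big)(t,\rho)\,dt+\iint_\Omega(B-Ev_r)\,dt\,dr .
\]
Use \eqref{signs}, and apply \eqref{gn} to $v$ on one side. Then replace $\psi$ by $\phi$, using \eqref{err} in the integrals and \eqref{mod} at the apex. The strip of width $h$ between $\Omega$ and the sides of $\TT$ contributes $O(K^2h\log(1/\rho))=O(1)$. The result is
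\begin{equation}\label{prop}
Y+D(\rho)\le C\Big(\int|\nabla v(t,\rho)|^2dt+P(\rho)+\log\frac1\rho\Big).
\end{equation}

\emph{Step 3. Iteration.} For $k\ge1$ let $y_k=Y+D(\Lambda^{-2k})$. Choose $\rho\in[\frac12\Lambda^{-2k},\Lambda^{-2k}]$ with $P(\rho)\le2(y_{k+1}-y_k)$. Then $h\ge\Lambda^{-2k-2}$. With $A=CK^\theta\log K$, \eqref{grad} and \eqref{prop} give
\[
y_k\le A(y_{k+1}-y_k)+C(A+k)\log K,
\]
that is,
\[
y_k\le\frac A{A+1}\,y_{k+1}+C\,\frac{A+k}{A+1}\log K .
\]
Since $P\le2K^2$, the sequence $y_k$ grows at most linearly. We may therefore iterate indefinitely, and
\[
y_1\le C\log K\sum_{j\ge0}\Big(\frac A{A+1}\Big)^j\frac{A+1+j}{A+1}=C(2A+1)\log K .
\]
This proves \eqref{goal} and Theorem~\ref{univ}.\qed

\subsection{Estimates in terms of the data}
Theorem~\ref{univ} gives $|\phi|\le M_0$ on $\{\xi\ge0,\ \eta<T_+\}$. The next lemma covers the rest of the backward cone.

\begin{Lemma}\label{ext}
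Let $u$ be a solution on the time interval $[0,b]$.
\begin{enumerate}
\item[(i)] We have $\phi^2\le C(1+e(0,b))$ on $\{t\ge0,\ \eta=b\}$.
\item[(ii)] Given $\eps,\delta>0$, there is $e_0(\eps,\delta)>0$ such that $e(0,b)\le e_0$ implies $|\phi|<\eps$ on $\{t\ge0,\ \eta\le b,\ r\ge\delta b\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $b=1$ and $\Omega=\{t\ge0,\ \xi\le0,\ \eta\le1\}$. Integrate the first identity in \eqref{null} over $\Omega$:
\[
\int_{-1}^02w_\xi^2[\xi,1]\,d\xi=\int_0^1(2w_\xi^2-G)(0,r)\,dr+\int_0^1G[0,\eta]\,d\eta+\frac12\iint_\Omega B\,d\xi\,d\eta .
\]
The first term on the right is at most $Ce(0,1)$, since $-G\le\mu w^2/(2r^2)$. The second is bounded by Theorem~\ref{univ}. The third is bounded by \eqref{signs}, since $t\le r$ on $\Omega$. Thus
\begin{equation}\label{holder}
|w[\xi,1]-w[\xi',1]|\le C(1+e(0,1))^{1/2}|\xi-\xi'|^{1/2},\qquad -1\le\xi,\xi'\le0 .
\end{equation}
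Together with Theorem~\ref{univ}, this proves (i).

For (ii), take a sequence of solutions with $e_n(0,1)\to0$, and fix $\delta'>0$. Then $e_n(0,b')\to0$ uniformly for $b'\in[\delta',1]$. By (i), $\phi_n$ is uniformly bounded on $\Omega\cap\{\xi\le-\delta'\}$, so $|Q_n|\le C(\delta')|w_n|$ there. D'Alembert's formula and Gronwall's lemma give $w_n\to0$ uniformly on this set. As $\delta'$ is arbitrary, \eqref{holder} and its rescalings show that $\phi_n\to0$ uniformly on $\Omega\cap\{r\ge\delta\}$, for every $\delta>0$.

The sum of the identities \eqref{null}, integrated over $\Omega$, now gives
\[
\FF_n(0,1)\le Ce_n(0,1)+\int_{-1}^0G_n[\xi,1]\,d\xi\longrightarrow0 .
\]
By \eqref{dil}, $\phi_n\to0$ in $L^{p+1}(\TT(0,1)\cap\{r\ge\delta\})$ for every $\delta>0$. By Theorem~\ref{univ} and \eqref{mod}, the $w_n$ are equicontinuous on $\TT(0,1)$. So the convergence is uniform on these sets.
\end{proof}

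By (i) and \eqref{hardy}, $\phi$ is bounded on the whole set $\{t\ge0,\ \eta<T_+\}$.

\section{Compactness procedure}\label{s4}

For $\ell\in\{0,2\}$ let $\PP_\ell=\{\xi\le-\ell,\ \xi\le\eta\le0\}$. This is the causal past of the point $[-\ell,0]$. For a function $W$ on $\PP_\ell$ we write $\Phi=r^{-\gamma}W$, and $Q$, $G$ are evaluated at $\Phi$.

\begin{Definition}
A \emph{conormal solution} on $\PP_\ell$ is a continuous function $W$ that solves \eqref{1d} weakly in the interior and satisfies
\begin{equation}\label{conormal}
|W|\le M_0r^\gamma,\qquad N_j:=\sup r^{j-\gamma}|\partial_\eta^jW|<\infty\quad\text{for all }j\ge1 .
\end{equation}
\end{Definition}

This smoothness in $\eta$ expresses the absence of incoming radiation. The constants $N_j$ are bounded in terms of $d,p,j$ alone. Indeed, for $j>\gamma$ we have $\partial_\eta^jW=\frac14\int_{-\infty}^\xi\partial_\eta^{j-1}Q\,d\xi'$. Interpolation on intervals $[\eta-r/4,\eta]$ gives $N_i\le C(1+N_j)^{i/j}$ for $i\le j$. By the Leibniz rule, $N_j\le C(1+N_j)^{(j-1)/j}$, and the claim follows. Conormal solutions also satisfy the bound in \eqref{mod} for differences in $\xi$, with the same proof.

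\begin{Proposition}\label{compact}
Let $u$ be a solution and $T=T_+$. Let $b_n,\lambda_n>0$ satisfy one of the conditions
\[
{\rm(G)}\quad T=\infty,\ \ b_n\to\infty,\ \ \lambda_n/b_n\to0;\qquad\qquad{\rm(F)}\quad T<\infty,\ \ b_n\to T,\ \ \lambda_n\to0 .
\]
Assume that the points $X_n=[b_n-\ell\lambda_n,b_n]$ lie in $\{t<T\}$. Assume also that, on the causal past of $X_n$ in $\{t\ge0\}$, we have $|\phi|\le M$ everywhere and $|\phi|\le M_0$ where $\xi\ge\xi_*$, with $M$ and $\xi_*<T$ independent of $n$. Then a subsequence of
\[
w_n[\xi,\eta]=\lambda_n^{-\gamma}w[b_n+\lambda_n\xi,\,b_n+\lambda_n\eta]
\]
converges locally uniformly on $\PP_\ell$ to a conormal solution $W$. Moreover $\partial_\eta w_n[\xi,\cdot]\to W_\eta[\xi,\cdot]$ in $L^2([\xi,0])$ for each $\xi$.
\end{Proposition}

When $\ell=0$ and $b_n<T$, the assumptions on $\phi$ hold by Section~\ref{s3}.

\begin{proof}
Constants in this proof may depend on $u$ and $M$. Write $s=s_p$, fix an integer $k>s$, and let $\DD_hf=f(\cdot+h)-f$. For an interval $J$, let $\|\DD_h^kf\|_J$ be the $L^2$ norm over those $\eta$ with $[\eta,\eta+kh]\subset J$, and put
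\[
|f|_J=\sup_{h>0}h^{-s}\|\DD_h^kf\|_J .
\]
We use the following standard facts on a unit interval \cite{RS96}. The quantity $\|f\|_\infty+|f|_J$ is an equivalent norm on $B^s_{2,\infty}(J)$ for every choice of $k>s$. The tame estimate $\|fg\|\le C(\|f\|_\infty\|g\|+\|f\|\|g\|_\infty)$ holds in this space and in $H^s$. The embedding $B^s_{2,\infty}\subset H^1$ is compact. If $f\in H^s$, then $|f|_J\le C\|f\|_{H^s}$ and $\|\DD_h^kf\|_J=o(h^s)$ as $h\to0$.

For $\xi<b$ put $y=b-\xi$ and $J(\xi,b)=[b-y/8,b]$. These intervals increase as $\xi$ decreases. The quantity $|w[\xi,\cdot]|_{J(\xi,b)}$ is scale invariant.

\emph{Step 1. An initial line.} We claim that for $b$ close to $T$ (in case (G), for $b$ large) there is $\xi_0=\xi_0(b)<0$ such that $w[\xi_0,\cdot]\in H^s(J(\xi_0,b))$ and
\[
\omega(b,h)=h^{-s}\|\DD_h^{k+1}w[\xi_0,\cdot]\|_{J(\xi_0,b)}
\]
is bounded. Moreover $\omega\to0$ as $h\to0$, uniformly in $b$, in case (F), and $\omega\to0$ as $b\to\infty$, uniformly in $h$, in case (G).

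Away from the axis, $w\in C_tH^s_r$ and $w_t\in C_tH^{s-1}_r$ locally. The operator $\partial_t^2-\partial_r^2$ is elliptic where the time frequency dominates, and $Q$ is locally as regular as $w$. By induction on the regularity, $w\in H^s_{\rm loc}((0,T)\times(0,\infty))$. In case (F), Fubini's theorem gives one $\xi_0\in[-T/2,-T/4]$ with $w[\xi_0,\cdot]\in H^s([3T/4,9T/8])$, which proves the claim.

In case (G), rescale so that $b=1$. As $b\to\infty$, the rescaled data for $w$ tend to zero in $H^s\times H^{s-1}([1/8,2])$, by the density of $C_c^\infty$ in $\HH$. Apply the small data theory for the one-dimensional equation \eqref{1d} on the domain of dependence of $[1/8,2]$, and then the elliptic argument above. It follows that the rescaled $w$ tends to zero in $H^s$ on the rectangle $[-1/2,-1/4]\times[3/4,1]$ of the $(\xi,\eta)$ plane. Fubini's theorem again provides $\xi_0$.

\emph{Step 2. Propagation along incoming rays.} Let $b$ be as in Step 1, and let $[\xi_1,b]$ be a point in the causal past of $X_n$ with $\xi_0<\xi_1<b$. For $\xi_0\le\xi\le\xi_1$ we have
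\begin{equation}\label{transport}
w_\eta[\xi,\eta]=w_\eta[\xi_0,\eta]+\frac14\int_{\xi_0}^\xi Q[\xi',\eta]\,d\xi' .
\end{equation}
Starting from $H^1$ and gaining up to one derivative at a time, we see that $w[\xi,\cdot]$ is bounded in $H^s(J(\xi,b))$ for these $\xi$. So
\[
N=\sup_{\xi_0\le\xi\le\xi_1}|w[\xi,\cdot]|_{J(\xi,b)}<\infty .
\]
The tame estimate and scaling give $|Q[\xi,\cdot]|_{J(\xi,b)}\le Cy^{-2}(1+N)$. Integrate \eqref{transport} over an $\eta$-interval of length $h$ and apply $\DD_h^k$. We get
\begin{equation}\label{besov}
h^{-s}\|\DD_h^{k+1}w[\xi,\cdot]\|_{J(\xi,b)}\le\omega(b,h)+C(1+N)\frac hy .
\end{equation}
For $h\ge\kappa y$ the left side is at most $C\kappa^{-s}$, because $|w|\le Mr^\gamma$. Hence $N\le C(\kappa^{-s}+\kappa N)$ for $0<\kappa<1$. Choosing $\kappa$ small, we find $N\le C$, uniformly in $b$, $\xi_1$ and $n$.

\emph{Step 3. The limit.} By Step 2, the $w_n$ are locally equicontinuous in $\eta$ away from the axis. They are equicontinuous in $\xi$ by \eqref{mod}, and $|w_n|\le Mr^\gamma$. So a subsequence converges locally uniformly to a weak solution $W$, with $|W|\le M_0r^\gamma$. The derivatives $\partial_\eta w_n[\xi,\cdot]$ converge in $L^2$ away from the axis by the compact embedding. They converge up to the axis because $\int_{J(\xi,b)}|\partial_\eta w_n|^2\le Cy^{2\gamma-1}$.

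In the limit, the term $\omega$ disappears from \eqref{besov}. Thus $W[\xi,\cdot]$ obeys scale-invariant $B^{s'}_{2,\infty}$ bounds on all the intervals $J(\xi,b)$, with $s'=s+1$. Suppose this holds for some $s'\ge s+1$, and let $k'>s'$. The computation leading to \eqref{besov} gives, for any $\xi_0<\xi$,
\[
\|\DD_h^{k'+1}W[\xi,\cdot]\|_{J(\xi,b)}\le Ch^{s'}(b-\xi_0)^{s-s'}+Ch^{s'+1}y^{s-s'-1}.
\]
Letting $\xi_0\to-\infty$ yields the bound for $s'+1$. By induction and Sobolev embedding, \eqref{conormal} holds.
\end{proof}

\begin{Definition}
For a conormal solution $W$ on $\PP_0$, put $\FF(a)=\int_a^0(2W_\eta^2-G)[a,\eta]\,d\eta$. The class $\LL$ consists of those $W$ for which $W_\xi[\cdot,0]\in L^2_{\rm loc}((-\infty,0))$ and, for all $a<a'<0$,
\begin{gather}
\int_a^{a'}(2W_\xi^2-G)[\xi,0]\,d\xi\le\FF(a)-\FF(a'),\label{E1}\\
\frac{\sigma-2}{p+1}\iint_{\TT(a,0)}r^{2\gamma-2}\Phi^{p+1}\,d\xi\,d\eta\le|a|\,\FF(a).\label{E2}
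\end{gather}
\end{Definition}

When $\ell=0$, the limits in Proposition~\ref{compact} belong to $\LL$. Indeed, \eqref{energy} and \eqref{dil} hold for $w_n$, the quantities $\FF$ converge, and the left side of \eqref{E1} is weakly lower semicontinuous. The same reasoning, with \eqref{mod} and the universal bounds on the $N_j$, shows that $\LL$ is compact for locally uniform convergence.

We can now state the rigidity result, which is proved in Sections~\ref{s6}--\ref{s7}.

\begin{Proposition}\label{rigid}
There is $0<\eps_0\le\min(1,\eps_*)$ such that:
\begin{enumerate}
\item[(a)] a conormal solution on $\PP_2$ with $|\Phi|\le\eps_0$ everywhere is zero;
\item[(b)] an element of $\LL$ with $|\Phi|\le\eps_0$ for $r\ge2$ is zero.
\end{enumerate}
\end{Proposition}

\section{Proof of Theorem~\ref{main}}\label{s5}

We assume Proposition~\ref{rigid} and write $T=T_+$. By part (b) of that proposition and the compactness of $\LL$, there is $L=L(d,p)\ge4$ such that, for $W\in\LL$,
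\begin{equation}\label{L}
|\Phi|\le\eps_0\ \text{ on }\TT(-L,0)\cap\{r\ge2\}\quad\Longrightarrow\quad|\Phi[-2,0]|<\eps_0/2 .
\end{equation}
Call a point \emph{active} if $\eta<T$ and $|\phi|\ge\eps_0/2$ there. A \emph{parent} of an active point $[\xi,\eta]$ of radius $r$ is an active point of $\TT(\eta-Lr,\eta)$ with radius at least $2r$.

\begin{Lemma}\label{parent}
If $T=\infty$, there are $b_0$ and $0<\delta_0\le1/(2L)$ such that every active point with $\eta\ge b_0$ and $r\le\delta_0\eta$ has a parent. If $T<\infty$, there is $0<\rho_0<T/2$ such that every active point with $\xi\ge T-\rho_0$ has a parent.
\end{Lemma}

\begin{proof}
Otherwise there are active points without parents such that $b_n=\eta_n$ and $\lambda_n=r_n$ satisfy (G) or (F). Proposition~\ref{compact} with $\ell=0$ gives an element of $\LL$ that violates \eqref{L}.
\end{proof}

Along a chain of successive parents $[\xi_i,\eta_i]$ we have $\eta_{i+1}\ge\eta_i-Lr_i$, and therefore
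\begin{equation}\label{chain}
2r_i\le r_{i+1}\le\tfrac12Lr_i,\qquad \eta_0-Lr_i\le\eta_i\le\eta_0 .
\end{equation}

\subsection{Global solutions}
Let $T=\infty$. Since $e(0,b)\to0$ as $b\to\infty$, Lemma~\ref{ext}(ii) allows us to increase $b_0$ so that no active point has $\eta\ge b_0$ and $r\ge\delta_0\eta$. Then every active point with $\eta\ge b_0$ has $r<\delta_0\eta$, and so has a parent.

Suppose that some active point has $\eta_0\ge3b_0$, and start a chain there. If $\eta_i\ge b_0$, then $Lr_i\le\eta_i/2$. By \eqref{chain}, $\eta_i\ge2\eta_0/3$, and hence $\eta_{i+1}\ge\eta_i/2\ge b_0$. So the chain is infinite, while $2^ir_0\le r_i\le\delta_0\eta_0$. This is impossible. Therefore $|\phi|<\eps_0/2$ for $t\ge3b_0$, and $u$ scatters by Proposition~\ref{crit}(a).

\subsection{Blow-up solutions}
Let $T<\infty$. We may assume that the lower limit in Theorem~\ref{main}(b) is finite.

\emph{Step 1. For each $\delta>0$, $\phi$ is bounded on $[0,T)\times[\delta,\infty)$.} Let $\tau=T-t_1\le\delta/4$ and $A=1+\|\vec u(t_1)\|_\HH$. Let $\mathcal M(t)$ be the supremum of $|\phi(t',r)|$ over $t_1\le t'\le t$ and $r\ge\delta/2+t'-t_1$. D'Alembert's formula for \eqref{1d}, together with \eqref{hardy}, gives
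\[
\mathcal M(t)\le CA+C\tau^2\delta^{-2}(1+\mathcal M(t))^p .
\]
Along a sequence $t_1\to T$ we have $A^2=O(|\log\tau|)$, so $\tau^2A^{p-1}\to0$. For one such $t_1$, a continuity argument bounds $\mathcal M$ up to time $T$.

\emph{Step 2. Active points accumulate at the vertex $(t,r)=(T,0)$.} Suppose not. Then for some $\delta>0$,
\begin{equation}\label{quiet}
|\phi|\le\eps_0/2\quad\text{on }\{\xi\ge T-\delta,\ \eta\le T,\ t<T\}.
\end{equation}
By Step 1 and Proposition~\ref{crit}(b), there are points $Y_n$ in $\{t<T\}$ that tend to the vertex and satisfy $|\phi(Y_n)|\ge\eps_0$. Among the points in the causal past of $Y_n$ with $\xi\ge T-\delta$ and $|\phi|\ge\eps_0$, choose $X_n$ with the least value of $t$.

By \eqref{quiet}, $T<\eta(X_n)\le\eta(Y_n)\to T$. By \eqref{quiet} and continuity, the only possible limit point of $X_n$ is the vertex. On the causal past of $X_n$ we have $|\phi|\le\eps_0$ where $\xi\ge T-\delta$. On the rest of it $t\le T-\delta/4$ for large $n$, so $\phi$ is bounded there by \eqref{hardy}. Apply Proposition~\ref{compact} with $\ell=2$, $b_n=\eta(X_n)$ and $\lambda_n=r(X_n)$. The limit satisfies $|\Phi|\le\eps_0$ and $|\Phi[-2,0]|=\eps_0$. This contradicts Proposition~\ref{rigid}(a).

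\emph{Step 3. Concentration at every scale.} Let $\kappa=(1+L(L+2)/2)^{-1}$ and $0<b\le\rho_0$. By Step 2 we can start a chain at an active point with $T-\xi_0\le\kappa b$. As long as $r_i\le L\kappa b/2$, \eqref{chain} gives
\[
T-\xi_i\le T-\eta_0+(L+2)r_i\le b ,
\]
so the chain can be continued. Stop at the first $i$ with $r_i\ge\kappa b$. We obtain an active point with $T-\xi_i\le b$, with $r_i\ge\kappa b$, and with time coordinate less than $T-\kappa b$.

Now let $T-\kappa b\le t<T$, and apply Lemma~\ref{ext}(ii) to the time-reversed solution $u(t-\cdot)$ on $[0,b]$. Because of the active point just found, $e(t,b)\ge e_0:=e_0(\eps_0/2,\kappa)$. This constant depends only on $d$ and $p$. By \eqref{hardy}, for all $t$ close to $T$,
\[
C\|\vec u(t)\|_\HH^2\ge\int_{(T-t)/\kappa}^{\rho_0}e(t,b)\frac{db}b\ge e_0\log\frac{\kappa\rho_0}{T-t}.
\]
This proves Theorem~\ref{main}.\qed

\section{Rigidity Method Part I: Decay}\label{s6}

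\begin{Lemma}\label{decay}
If $\eps_0$ is small enough, then Proposition~\ref{rigid}(a) holds, and every conormal solution on $\PP_0$ with $|\Phi|\le\eps_0$ for $r\ge2$ satisfies
\begin{equation}\label{dec}
|W|\le Cr^{1/4},\qquad|W_\eta|\le Cr^{-3/4}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $y=\eta-\xi=2r$, $Z_i=(y^2\partial_\eta)^iW$ and $f_i=(y^2\partial_\eta)^i(\Phi^{p-1}W)$. By \eqref{conormal}, $|Z_i|+|f_i|\le C_iy^{\gamma+i}$. The equation is $W_{\xi\eta}=y^{-2}(f_0-\mu W)$. For $j\ge1$ it implies
\[
\partial_\xi Z_j+\frac{2j}yZ_j=\big(j(j-1)-\mu\big)Z_{j-1}+f_{j-1}.
\]
The case $j=1$ is the equation itself. The induction step uses
\[
y^2\partial_\eta\Big(\partial_\xi Z_j+\frac{2j}yZ_j\Big)=\partial_\xi Z_{j+1}+\frac{2j+2}yZ_{j+1}-2jZ_j .
\]
Fix $j=\lceil m\rceil$, so that $c_j=j(j-1)-\mu\ge0$ and $j>\gamma$. Integrating from $\xi=-\infty$ and from the axis, respectively, we get
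\begin{align}
Z_j[\xi,\eta]&=y^{2j}\int_{-\infty}^\xi(\eta-\xi')^{-2j}\big(c_jZ_{j-1}+f_{j-1}\big)[\xi',\eta]\,d\xi',\label{in}\\
Z_{i-1}[\xi,\eta]&=\int_\xi^\eta(\eta'-\xi)^{-2}Z_i[\xi,\eta']\,d\eta',\qquad 1\le i\le j.\label{out}
\end{align}
Both paths of integration stay in $\PP_\ell$.

Let $0<\beta<m$ and suppose that $|Z_j|\le y^{\beta+j}$. By \eqref{out}, $|Z_{j-1}|\le y^{\beta+j-1}/(\beta+j-1)$, and $|Z_i|\le C_\beta y^{\beta+i}$ for all $i<j$. So the term $c_jZ_{j-1}$ contributes at most $\vartheta(\beta)y^{\beta+j}$ to \eqref{in}, where
\[
\vartheta(\beta)=\frac{c_j}{(j+\beta-1)(j-\beta)}=\frac{j(j-1)-m(m-1)}{j(j-1)-\beta(\beta-1)}<1 .
\]
Next consider a point such that $|\Phi[\xi,\cdot]|\le\eps_0$ on $[\eta-y/8,\eta]$. Interpolation with the universal bounds \eqref{conormal} gives $|(y\partial_\eta)^i\Phi|\le C\eps_0^{1/2}$ there, for $i<j$. Since $p-1\ge2$,
\begin{equation}\label{fsmall}
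|f_{j-1}|\le C\eps_0\sum_{i<j}y^{j-1-i}|Z_i| .
\end{equation}

In the situation of Proposition~\ref{rigid}(a), \eqref{fsmall} holds everywhere. Then $\mathcal N=\sup y^{-\gamma-j}|Z_j|$ is finite and satisfies $\mathcal N\le(\vartheta(\gamma)+C\eps_0)\mathcal N$. For small $\eps_0$ this gives $Z_j=0$, and $W=0$ by \eqref{out}.

In the second situation, \eqref{fsmall} holds for $r\ge4$, while $|f_{j-1}|\le Cy^{1/4+j-1}$ for $r\le4$. For $\tau>0$ the quantity
\[
\mathcal N_\tau=\sup\frac{|Z_j|}{y^{1/4+j}+\tau y^{\gamma+j}}
\]
is finite. The computation above applies to each of the two powers, and gives
\[
\mathcal N_\tau\le\big(\max(\vartheta(1/4),\vartheta(\gamma))+C\eps_0\big)\mathcal N_\tau+C,
\]
with $C$ independent of $\tau$. For small $\eps_0$ we get $\mathcal N_\tau\le C$. Letting $\tau\to0$ and using \eqref{out}, we obtain \eqref{dec}.
\end{proof}

\section{Rigidity Method Part II: Nonradiative Solutions}\label{s7}

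\begin{Lemma}\label{nonrad}
Let $V$ be a continuous weak solution of \eqref{1d} on $\R\times(0,\infty)$ with
\[
|V|\le C\min(r^\gamma,r^{1/4}),\qquad|V_t|\le Cr^{-3/4}.
\]
Then $V=0$.
\end{Lemma}

\begin{proof}
Write $\|f\|(r)=\sup_t|f(t,r)|$. The equation reads
\begin{equation}\label{lin}
V_{rr}-V_{tt}-\mu r^{-2}V=f,
\end{equation}
with $f=-r^{-\sigma}V^p$.

\emph{Step 1. Solving from infinity.} For a general source $f$, solve \eqref{lin} in $r\le R$ with zero Cauchy data on $r=R$. By d'Alembert's formula, the solution $Y$ satisfies
\[
\|Y\|(r)\le\int_r^R(\rho-r)\big(\mu\rho^{-2}\|Y\|+\|f\|\big)(\rho)\,d\rho .
\]
The kernel is positive, so we may compare with the ordinary differential equation $z''=\mu r^{-2}z+\|f\|$. This gives
\[
\|Y\|(r)\le\int_r^R\frac{\rho^mr^{1-m}-r^m\rho^{1-m}}{2m-1}\|f\|(\rho)\,d\rho .
\]
If $\int^\infty\rho^m\|f\|\,d\rho<\infty$, the same bound applied to differences shows that $Y$ converges as $R\to\infty$. The limit $\mathcal Rf$ solves \eqref{lin}. The operator $\mathcal R$ is linear, commutes with time translations, and satisfies
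\begin{equation}\label{R}
\|\mathcal Rf\|(r)\le Cr^{1-m}\int_r^\infty\rho^m\|f\|(\rho)\,d\rho .
\end{equation}
Our source $f=-r^{-\sigma}V^p$ is admissible, because $m(p-2)-p/4>1$. This holds both for $m\ge2$, $p\ge3$ and for $m=3/2$, $p\ge5$.

\emph{Step 2. The function $H=V-\mathcal Rf$ does not depend on $t$.} It solves the homogeneous equation. Let $H_\psi$ be its convolution in $t$ with a Schwartz function $\psi$ such that $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. By the bound on $V_t$ and \eqref{R}, $H_\psi$ and its time derivatives tend to zero as $r\to\infty$, uniformly in $t$. By the equation and interpolation, so does $\partial_rH_\psi$.

The time frequencies of $H_\psi$ lie in a compact set that avoids zero, so $\|H_\psi\|\le C_\psi\|\partial_tH_\psi\|$. Integrating along characteristics from infinity, we find
\[
\|H_\psi\|(r)\le C_\psi\|\partial_tH_\psi\|(r)\le C_\psi\mu\int_r^\infty\rho^{-2}\|H_\psi\|(\rho)\,d\rho .
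\]
By Gronwall's lemma $H_\psi=0$. Thus $H(\cdot,r)$ is a bounded function whose Fourier transform is supported at the origin, and it is constant.

\emph{Step 3. The function $V$ does not depend on $t$.} Fix $h$ and let $\zeta(r)=r^{m-1}\|V(\cdot+h)-V\|(r)$. By Step 2, $V(\cdot+h)-V=\mathcal R(f(\cdot+h)-f)$. So \eqref{R} shows that $\zeta$ is bounded for large $r$, and that
\[
\zeta(r)\le C\int_r^\infty\rho^{1-\nu}\zeta(\rho)\,d\rho,\qquad\nu=(p-1)(m-\tfrac14)>2 .
\]
By Gronwall's lemma, $\zeta=0$ for all $r>0$.

\emph{Step 4. The Pohozaev identity.} The function $U=r^{-m}V$ solves $-\Delta U=U^p$ for $r>0$. We have $|V''|\le Cr^{-2}|V|$, so by interpolation
\[
r^d\big(U_r^2+r^{-2}U^2+U^{p+1}\big)\le C\min(r^{2\gamma-1},r^{-1/2}).
\]
We may therefore multiply the equation by $U$ and by $rU_r$ and integrate, with no boundary terms. This gives
\[
\Big(\frac{d-2}2-\frac d{p+1}\Big)\int|\nabla U|^2dx=0 .
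\]
Since $p$ is supercritical, $U=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}(b)]
Let $W\in\LL$ satisfy $|\Phi|\le\eps_0$ for $r\ge2$. By \eqref{conormal} and \eqref{dec},
\begin{equation}\label{dom}
W_\eta^2+|G|\le C\min(1,r^{-3/2}),\qquad|Q|\le Cr^{-7/4}.
\end{equation}
Together with \eqref{E2}, this gives $0\le\FF(a)\le C$. Since $\eps_0\le1$, we have $G\le0$ for $r\ge2$. By \eqref{E1}, $\FF$ is therefore nonincreasing on $(-\infty,-4]$, and
\begin{equation}\label{rad}
\int_{-\infty}^{-4}W_\xi^2[\xi,0]\,d\xi<\infty .
\end{equation}

Consider the time translates $W_n[\xi,\eta]=W[\xi-n,\eta-n]$. By \eqref{conormal} and \eqref{mod}, a subsequence converges locally uniformly to a weak solution $V$ on the whole half-plane $r>0$. It satisfies $|V|\le C\min(r^\gamma,r^{1/4})$ and $|V_\eta|\le Cr^{-3/4}$. Moreover,
\[
\partial_\xi W_n[\xi,\eta]=W_\xi[\xi-n,0]-\frac14\int_{\eta-n}^0Q[\xi-n,\eta']\,d\eta' .
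\]
The first term tends to zero in $L^2_{\rm loc}$ by \eqref{rad}, and the second is $O(r^{-3/4})$ by \eqref{dom}. Hence $|V_t|\le Cr^{-3/4}$, and $V=0$ by Lemma~\ref{nonrad}.

By interpolation with \eqref{conormal}, $\partial_\eta W_n\to0$ pointwise as well. By \eqref{dom} and dominated convergence, along the subsequence,
\[
\FF(-n)=\int_0^n\big(2(\partial_\eta W_n)^2-G_n\big)[0,\eta]\,d\eta\longrightarrow0 .
\]
Since $\FF$ is nonincreasing, $\FF(a)\le0$ for all $a\le-4$. By \eqref{E2}, $W=0$.
\end{proof}

\end{document}
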